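# The tropical vertex in the dense cone: exact equations, the $k^{-5/2}$ law, and Douglas' function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit polynomial equations for every wall function of the tropical vertex. We prove that the invariants grow like $Ck^{-5/2}e^{H}$ along every line of rational slope in the dense cone, and we give a variational formula for $H$. For Kronecker quivers this determines the function in Douglas' conjecture. That function is differentiable exactly at the irrational slopes. At each rational slope, the jump of its derivative is given by the wall function.

## 1. Introduction

Fix integers $\ell_1,\ell_2\ge1$. Write $\mathbf x^m=x^{m_1}y^{m_2}$ and $m\wedge n=m_1n_2-m_2n_1$. For a primitive $p\in\mathbb N^2$ and $f_p\in1+z\mathbb Q[[z]]$, let
$$\theta_p(\mathbf x^m)=\mathbf x^mf_p(\mathbf x^p)^{p\wedge m}.$$
Let $S=\theta_{(1,0)}$ and $T=\theta_{(0,1)}$, with functions $(1+z)^{\ell_1}$ and $(1+z)^{\ell_2}$. There is a unique factorization
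$$T^{-1}STS^{-1}=\prod_{p\in\mathbb Z_{>0}^2\text{ primitive}}\theta_p,\tag{1}$$
with slopes decreasing from left to right. Define $N_D$ by $\log f_p=\sum_k kN_{kp}z^k$.

The $N_D$ are sums of genus zero relative Gromov–Witten invariants [GPS]. If $\ell_1=\ell_2=\ell$ and $D$ is primitive, then $N_D=\ell\,\chi(M_D)$, where $M_D$ is the moduli space of stable representations of the $\ell$-Kronecker quiver [R1].

Gross and Pandharipande [GP] ask what the $f_p$ are, whether they are algebraic, and how the invariants grow (Douglas' conjecture). The difficult case is $\ell_1\ell_2>4$, in the *dense cone*
$$\mathcal C=\{D\in\mathbb R_{>0}^2:\ D_1^2/\ell_1+D_2^2/\ell_2<D_1D_2\}.$$
Let $I\subset(1/\ell_1,\ell_2)$ be its interval of slopes $D_2/D_1$.

### Previous results

- The function $f_{(1,1)}$ was determined by Reineke [R2] and Reineke–Weist [RW]. Burcroff–Lee–Mou [BLM] gave a counting formula for all coefficients.
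- Kontsevich and Soibelman announced algebraicity for all slopes, by an argument that produces no equations (see [KS], [Ma]). Mainiero [Ma] conjectured equations for the ray $(3,2)$ when $\ell=3$.
- Weist [We] found the growth at slope 1 and conjectured a closed formula for Douglas' function. Córdova–Shao [CS] computed the integer slopes, subject to a numerically checked saddle point claim, and found that formula to be false. They conjectured a power-law correction to exponential growth in general.
- Okada [Ok] recently proved Douglas' conjecture: $D_1^{-1}\log\chi(M_D)$ converges to a continuous function of the limiting slope. His theorem does not give the function or the correction.

### New results

**Theorem A.** *Let $d=(a,b)\in\mathbb Z_{>0}^2$ be primitive. There are unique Laurent polynomials*
$$P=1+\sum_{i=1}^bP_iw^i,\quad Q=1+\sum_{i=1}^aQ_iw^{-i},\quad U=\sum_{i=0}^{a\ell_2}U_iw^{-i},\quad V=\sum_{i=0}^{b\ell_1}V_iw^i$$
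*over $\mathbb Q[[x,y]]$, all equal to $1$ at $x=y=0$, such that*
$$PU=1+xw^bQ^{\ell_2},\qquad QV=1+yw^{-a}P^{\ell_1}.$$
*The wall function is given by $f_d(z)^a=U_0^{\ell_1}$ at $z=x^ay^bU_0^{-\ell_1b}$. In particular it is algebraic.*

The main theorems use the greedy elements of Lee–Li–Zelevinsky [LLZ]. For $D\in\mathbb N^2$, let $\vartheta_{-D}=\mathbf x^{-D}\sum_{i,j\ge0}c(i,j)x^iy^j$, where $c(0,0)=1$ and $c(i,j)$ is the larger of
$$\sum_{k=1}^i(-1)^{k-1}c(i-k,j)\binom{\ell_1(D_2-j)+k-1}{k},\qquad \sum_{k=1}^j(-1)^{k-1}c(i,j-k)\binom{\ell_2(D_1-i)+k-1}{k}.$$
Here $\binom nk=0$ for $n<k$. For $h\in\mathbb R^2$ put
$$G(D,h)=\lim_{j\to\infty}\frac1j\log\vartheta_{-jD}(e^{h_1},e^{h_2}),$$
and extend to real $D$ by homogeneity and continuity. For $D\in\mathcal C$ and $r\in I$ put
$$H(D)=\min_{h\in\mathbb R^2}G(D,h),\qquad F(r)=H(1,r).$$

**Theorem B.** *Let $d\in\mathcal C$ be primitive. The radius of convergence of $f_d$ is the algebraic number $\rho_d=e^{-H(d)}<1$, and $1<f_d(\rho_d)<\infty$. There is $C_d>0$ such that, for every $D_0\in\mathbb Z^2$,*
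$$N_{kd+D_0}\sim C_d\,k^{-5/2}\,e^{H(kd+D_0)}\qquad(k\to\infty).$$

**Theorem C.** *The function $F$ is locally Lipschitz on $I$ and differentiable at every irrational point. At $r=b/a$ in lowest terms it has one-sided derivatives, and*
$$F'(r+)-F'(r-)=a\log f_{(a,b)}(\rho_{(a,b)})>0.$$

If $d\wedge D_0=1$, all the vectors $kd+D_0$ are primitive. So for $\ell_1=\ell_2$ the function $F$ agrees with Okada's limit at rational slopes, and hence on all of $I$.

**Corollary.** *For every $\ell\ge3$, Douglas' function is $F$ on $I$. It has a corner at every rational slope in $I$ and is differentiable at every irrational one.*

Okada's theorem is used only for this corollary. Theorem B concerns lines of rational slope, and we do not claim its precision in irrational directions.

**Example.** For $d=(1,1)$ and $s=P_1Q_1$, Theorem A gives $f=(1-s)^{-\ell_1\ell_2}$ and $z=s(1-s)^{\ell_1\ell_2-\ell_1-\ell_2}$, the known answer. For $\ell=3$ we get $\rho=27/256$ and $f(\rho)=(4/3)^9$. Theorems B and C then give
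$$N_{k,k+1}N_{k,k-1}/N_{k,k}^2\to(4/3)^9.$$
This agrees with the exact formulas $N_{k,k}=\frac9{4k^2}\binom{4k}k$ and $N_{k,k+1}=\frac9{(k+1)(2k+3)}\binom{4k+6}k$ of [R2], [We].

**Method.** As in [GMN] and [KS], we treat (1) as a Riemann–Hilbert problem. Each rational slope then yields an area-preserving family of rational curves, which acquires a cusp at $z=\rho_d$, much as in Laplacian growth. The key estimate, Proposition 3.3, identifies $-\log z$ with the convex function $G$. We use it to show that the cusp is ordinary and that no other singularity contributes.

## 2. Cuts and the proof of Theorem A

A *cut* $\sigma$ is either an irrational $r>0$, or a symbol $r^-$ or $r^+$ placed just below or just above a rational $r>0$. Cuts carry the order topology.

Given a cut at $r$, the *weight* of $\mathbf x^m$ is $\nu(m)=rm_1-m_2$. For a series $W$, we write $[W]_{\ge0}$ for its part of weight $\ge0$, and similarly for other ranges. We write $[\mathbf x^m]W$ for a coefficient, and $W\succeq0$ if all coefficients are nonnegative.

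Let $A$ be the composite of the $\theta_p^{-1}$ with slope above $\sigma$, applied in order of decreasing slope starting with $T^{-1}$. Let $B$ be the composite of the $\theta_p$ with slope below $\sigma$, applied in order of increasing slope starting with $S$. Equation (1) says $ST=A^{-1}B$. Put
$$\Psi_\sigma=AS=BT^{-1},\qquad X=X_\sigma=\Psi_\sigma(x),\qquad Y=Y_\sigma=\Psi_\sigma(y).$$
Then
$$X=A(x)=B(x)(1+Y)^{\ell_2},\qquad Y=B(y)=A(y)(1+X)^{\ell_1}.\tag{2}$$
"By symmetry" will mean exchanging $x,\ell_1,A,X$ with $y,\ell_2,B,Y$.

The map $A$ never raises weights, and $B$ never lowers them. By (2), the weights of $X$ lie in $[r-\ell_2,r]$ and those of $Y$ lie in $[-1,\ell_1r-1]$. Also
$$X\equiv x(1+y)^{\ell_2}\pmod{x^2},\qquad Y\equiv y(1+x)^{\ell_1}\pmod{y^2}.\tag{3}$$
Each coefficient of $\Psi_\sigma(\mathbf x^m)$ is locally constant in $\sigma$.

*Proof of Theorem A.* At $x=y=0$ the linearization of the system sends $(\delta P,\delta U,\delta Q,\delta V)$ to $(\delta P+\delta U,\delta Q+\delta V)$. This is bijective. So the system has a unique power series solution, and that solution is algebraic.

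Take $r=b/a$, $\sigma=r^+$, $z=\mathbf x^d$ and $f=f_d(z)$. Then $A$ involves only walls of negative weight. The map $B$ consists of walls of positive weight followed by $\theta_d$. Put $\hat y=yf^a$, and define series with constant term 1 by
$$X=xQ^{\ell_2},\quad Y=\hat yP^{\ell_1},\quad A(y)=\hat yU^{-\ell_1},\quad B(x)=xV^{-\ell_2}.\tag{4}$$
The weights of $P-1$, $Q-1$, $U$ and $V$ are respectively $>0$, $<0$, $\le0$ and $\ge0$. The weight zero part of $U$ is $U_0=f^{a/\ell_1}$.

Equation (2) becomes
$$PU=1+X,\qquad QV=1+Y.\tag{5}$$
Hence the weights of $P$, $Q$, $U$ and $V$ are respectively $\le r$, $\ge-1$, $\ge-\ell_2$ and $\le\ell_1r$. Use $(x,\hat y)$ as variables, which preserves weights, and mark weight $\nu$ by $w^{a\nu}$. This gives the solution of the system.

Finally, $U_0$ is an algebraic series in the single variable $x^a\hat y^b=zU_0^{\ell_1b}$. So $f$ is algebraic over $\mathbb Q(z)$. ∎

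It follows that, at a rational cut, each of the finitely many weight components of $X$ and $Y$ is a monomial times an algebraic series in $z$. By (2), the components of extreme weight are monomials times powers of $f$.

## 3. The key estimate

### 3.1 Quoted results

Draw the two coordinate axes with their functions, and the rays $-\mathbb R_{\ge0}p$ with the functions $f_p$. Under the substitution $x=x_1^{\ell_2}$, $y=x_2^{\ell_1}$, this is the scattering diagram of a rank two cluster algebra, in the $\mathbf d$-vector convention of [C+].

A *broken line* comes from infinity carrying a monomial. While its exponent is $m$, it moves with velocity $-m$. On crossing the wall $p$, it replaces $\mathbf x^m$ by a term of $\mathbf x^mf_p^{|p\wedge m|}$. Let $\vartheta_m$ be the sum of the final monomials of the broken lines with initial monomial $\mathbf x^m$ and a fixed generic endpoint in the first quadrant.

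We use the following results of [GHKK, §§1, 3, 6] and [C+].

**(F1)** $f_p=\prod_k(1+z^k)^{c_{kp}}$ with $c_{kp}\in\mathbb N$.

**(F2)** The $\vartheta_m$ are the greedy elements of the cluster algebra, and $\vartheta_m=\mathbf x^m$ for $m\in\mathbb N^2$. For an endpoint in the fourth quadrant, the broken line sum is the Laurent polynomial $S\vartheta_m$. For an endpoint of irrational slope $\sigma$ in the third quadrant, it is $\Psi_\sigma\vartheta_m$. Hence $\Psi_\sigma\vartheta_m\succeq\mathbf x^m$ for every cut. In particular $X$ and $Y$ have coefficients in $\mathbb N$.

**(F3)** The product $\vartheta_m\vartheta_{m'}$ is a finite $\mathbb N$-linear combination of theta functions, and $\vartheta_{m+m'}$ occurs in it. For $D\in\mathbb Z_{>0}^2$, the coefficient of $\vartheta_{-D}$ is $[\mathbf x^{-D}]\Psi_\sigma(\vartheta_m\vartheta_{m'})$, where $\sigma$ is either cut at the slope of $D$.

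By (F3), $\log\vartheta_{-D}(e^h)$ is subadditive in $D$, and it is at least $-D\cdot h$. So $G$ exists, is locally bounded, and is convex and homogeneous in $D$. It is therefore locally Lipschitz in $D\in\mathbb R^2_{>0}$, uniformly for bounded $h$.

Write $G_r(h)=G((1,r),h)$. Since $\vartheta_{-D}\succeq0$ and $S\vartheta_{-D}\succeq0$,
$$G_r\text{ is convex in both coordinate systems }(h_1,h_2)\text{ and }(h_1,\ h_2-\ell_1\log(1+e^{h_1})).\tag{6}$$

The exponents $-D$, $-D+(\ell_1D_2,0)$ and $-D+(0,\ell_2D_1)$ occur in $\vartheta_{-D}$. For $D\in\mathcal C$ their triangle contains the origin in its interior. So
$$G_r(h)\ge c|h|\tag{7}$$
with $c>0$ locally uniform in $r\in I$. Hence the minimum defining $F$ is attained, and $F$ is locally Lipschitz.

### 3.2 Two lemmas

In the rest of §3 and in §4, $r=b/a\in I$ is rational, $d=(a,b)$ is primitive, $f=f_d$ and $\sigma=r^\pm$.

**Lemma 3.1.**

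(a) *If $m\in\mathbb N^2$ or $\nu(m)<0$, then $[A\mathbf x^m]_{\ge0}\succeq0$, and its exponents lie in $\mathbb N^2$.*

(b) *If $q\in\mathbb N^2$ and $W\in\mathbb N[X]$, then $[A(\mathbf x^q)W]_{\ge0}\succeq\big[[A\mathbf x^q]_{\ge0}W\big]_{\ge0}$.*

*Proof.* Modulo terms of high degree, $A=\theta_{p_n}^{-1}\cdots\theta_{p_1}^{-1}$. Write $A=A_i'A_i$, where $A_i$ consists of the first $i$ maps applied.

A monomial of negative weight produces only monomials of negative weight. If $m\in\mathbb N^2$ and $\nu(m)\ge0$, then $m\wedge p_i\ge0$, so $\theta_{p_i}^{-1}\mathbf x^m\succeq0$ by (F1). This proves (a), for $A$ and also for every $A_i'$.

For (b), put $C_0=\mathbf x^q$ and $C_i=\theta_{p_i}^{-1}[C_{i-1}]_{\ge0}\succeq0$. Then
$$A\mathbf x^q-[A\mathbf x^q]_{\ge0}=\sum_{i=0}^nA_i'\big([C_i]_{<0}\big).$$
The series $A_i(x)$ is either $x$ or the series $X$ of another cut, so $A_i(x)\succeq0$. Thus $W=A_i'(W_i)$ for a power series $W_i\succeq0$. Multiply the display by $W$ and apply (a) to each $A_i'([C_i]_{<0}W_i)$. ∎

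**Lemma 3.2.** *Let $D=jd$ with $j\ge1$.*

(a) *Summing over $0<q_1\le D_1$ and $0<q_2\le D_2$,*
$$\vartheta_{-D}\preceq\sum_q\mathbf x^{-q}\Big((1+x)^{\ell_1q_2}\,[\mathbf x^D]A\mathbf x^q+(1+y)^{\ell_2q_1}\,[\mathbf x^D]B\mathbf x^q\Big).$$

(b) *Every exponent $m$ of $S\vartheta_{-D}-\mathbf x^{-D}$ has $\nu(m)<0$ or $m_2>0$.*

*Proof.* Bends are radial, so a broken line turns around the origin in a fixed sense. Both coordinates of its exponent are nondecreasing. A line that has crossed the $x$-axis downwards has $m_2>0$ from then on, and cannot cross that axis upwards.

Consider a line ending in the fourth quadrant. Either it has crossed the $x$-axis downwards, or it has come counterclockwise from the direction $-d$ and crossed only walls of negative weight. This proves (b).

A counterclockwise line ending in the first quadrant crosses the rays of slope $>r$, then the negative $y$-axis, then the positive $x$-axis, and nothing else. In the fourth quadrant it moves up and to the right. Its exponent there is therefore $-q$, with $q$ as in (a). The last crossing selects a term of $\mathbf x^{-q}(1+x)^{\ell_1q_2}$.

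The earlier bends select a term of $A^{-1}(\mathbf x^{-D})$, expanded wall by wall. No negative term of this expansion contributes to $\mathbf x^{-q}$. Indeed, every exponent $m$ that occurs has $d\wedge m\ge0$. If also $p\wedge m<0$ at a wall $p$, then $m$ lies in the cone spanned by $d$ and $p$, and all later exponents lie in $\mathbb N^2$.

So the earlier bends contribute at most $[\mathbf x^{-q}]A^{-1}\mathbf x^{-D}$. Each $\theta_p$ preserves constant terms, so this equals $[\mathbf x^D]A\mathbf x^q$. Clockwise lines are handled by symmetry. ∎

### 3.3 The band

Evaluate series at $(x,y)=(e^{\xi_1},e^{\xi_2})$, and put $u=-\xi_2$ and $v=\xi_1+r\xi_2$. Then $\mathbf x^m=e^{\nu(m)u+m_1v}$ and $z=e^{av}$.

Let $\rho=e^{av_c}\in(0,\infty]$ be the least radius of convergence of the weight components of $X_{r^+}$ and $Y_{r^+}$. One of these components is $yf^a$. Since $\Psi_{r^+}=\theta_d\Psi_{r^-}$,
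$$(X,Y)_{r^-}(u,v)=(X,Y)_{r^+}(u+a\log f,\ v).\tag{8}$$

For $v<v_c$ put $h(\xi)=(h_1,h_2)=(\log X,\log Y)$. Both functions are convex, and $h_{1,v}\ge1$. Every $\theta_p$ preserves $d\log x\wedge d\log y$, so
$$h_{1,u}h_{2,v}-h_{1,v}h_{2,u}=1.\tag{9}$$

By (3), $X$ and $Y$ each have weights of both signs. So $h_i$ is strictly convex in $u$ and has a unique minimum point $u_i(v)$. At $u_1$, equation (9) gives $h_{2,u}=-1/h_{1,v}<0$. Hence $u_1<u_2$. The *band* is the set where $v<v_c$ and $u_1(v)\le u\le u_2(v)$.

**Proposition 3.3.** *Let $D=jd$. Then $\vartheta_{-D}(e^{h(\xi)})\ge z^{-j}$ whenever $v<v_c$. On the band,*
$$\vartheta_{-D}(e^{h(\xi)})\le2D_1D_2\,z^{-j}.$$
*Consequently $G_r(h(\xi))\ge-v$, with equality on the band.*

*Proof.* For large $n$, $(XY)^n\Psi_\sigma\vartheta_{-D}$ is a polynomial in $X$ and $Y$. By positivity, $\Psi_\sigma\vartheta_{-D}$ therefore converges at $\xi$, with value $\vartheta_{-D}(e^{h(\xi)})$. The lower bound follows from (F2).

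For the upper bound we may assume $u_1<u<u_2$. Apply Lemma 3.1(b) with $W=X^n(1+X)^{\ell_1q_2}$. By (2), $A(\mathbf x^q)W=X^{n+q_1}Y^{q_2}\succeq0$. So, at $\xi$,
$$X^{n+q_1}Y^{q_2}\ge[A\mathbf x^q]_{\ge0}\,[W]_{\ge0}.$$
The terms of $X(\xi)$, normalized to have sum 1, define a bounded random weight with mean $h_{1,u}>0$. By the law of large numbers, $[W]_{\ge0}/W\to1$ at $\xi$ as $n\to\infty$. Hence
$$z^j\,[\mathbf x^D]A\mathbf x^q\le[A\mathbf x^q]_{\ge0}(\xi)\le X^{q_1}Y^{q_2}(1+X)^{-\ell_1q_2}.$$
The symmetric bound holds for $B$, because $h_{2,u}<0$. So each of the $2D_1D_2$ terms in Lemma 3.2(a), evaluated at $(X,Y)$, is at most $z^{-j}$. ∎

## 4. The cusp

**Proposition 4.1.** *We have $\rho<1$. The series $X,Y,f$ converge at $v=v_c$, and $f$ has no zero in $|z|\le\rho$. Moreover $u_1(v_c)=u_2(v_c)=:u_c$. The point $h^c=h(u_c,v_c)$ minimizes $G_r$, and $F(r)=-v_c$.*

*Proof.* On the band, $-v\ge c|h|$ by (7). So $v_c\le0$, and $h$ stays bounded on the band as $v\to v_c$. Since $\xi_i\le h_i$ and $\xi_1+r\xi_2=v$, the point $\xi$ also stays bounded. Convergence at $v_c$ follows by monotone convergence.

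If $\rho$ were 1, these series with coefficients in $\mathbb N$ would be polynomials, which would give $\rho=\infty$. So $\rho<1$. By (F1), $f\ne0$ on the closed disc.

Expand the weight components in Puiseux series in $\varepsilon=v_c-v$. By Pringsheim's theorem some non-integer exponent occurs. Let $\beta>0$ be the least one, and let $\tilde X(u),\tilde Y(u)$ be the coefficients of $\varepsilon^\beta$. All $v$-derivatives of the components are nonnegative, so the nonzero components of $\tilde X$ and $\tilde Y$ have a common sign.

The coefficient of $\varepsilon^{\beta-1}$ in $X_uY_v-X_vY_u=XY$ gives $X_u\tilde Y=Y_u\tilde X$ at $v_c$. Hence neither $\tilde X$ nor $\tilde Y$ is identically zero, and so neither has a real zero. It follows that $u_1(v_c)=u_2(v_c)$.

By (9), $h$ is a local diffeomorphism. At the image of an interior point of the band, Proposition 3.3 gives $\nabla G_r=(h_{2,u},-h_{1,u})$. This tends to $0$ as $v\to v_c$. By convexity $h^c$ minimizes $G_r$, with value $-v_c$. ∎

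Put $\mu(v)=\min_uh_1(u,v)$. This function is convex and strictly increasing.

**Lemma 4.2.** *For $0<\varepsilon\le1$ we have $\mu(v_c)-\mu(v_c-\varepsilon)\le C\varepsilon^{2/5}$. The constant is uniform over the rational cuts in a compact subset of $I$.*

*Proof.* The bounds in the previous proof are uniform. So $u_1(v)$ and $\mu(v)$ are uniformly bounded for $v_c-1\le v\le v_c$. By (3), so are all $u$ with $h_1(u,v)\le\mu(v_c)$.

The derivative $h_{1,uu}$ is the variance of the random weight. On this set, the terms $x$ and $xy^{\ell_2}$ have probability bounded below. Hence $h_{1,uu}\ge c$ there, and $|h_{1,u}|\ge c\sqrt{h_1-\mu}$.

Put $v_0=v_c-\varepsilon$, $\eta=\mu(v_c)-\mu(v_0)$ and $s=\mu(v_0)+\eta/2$. Define $v_1$ by $\mu(v_1)=s$. For $v_0\le v\le v_1$, let $u_-\le u_+$ be the solutions of $h_1=s$, and put $t_\pm(v)=h_2(u_\pm,v)$.

By (9), $t_\pm'=1/h_{1,u}(u_\pm,v)$. So $t_+$ increases and $t_-$ decreases to a common value $t_*$ at $v_1$. Convexity of $\mu$ gives $s-\mu(v)\ge\frac\eta2\frac{v_1-v}{v_1-v_0}$. Therefore
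$$t_-(v_0)-t_+(v_0)\le C\int_{v_0}^{v_1}\frac{dv}{\sqrt{s-\mu(v)}}\le\frac{C'\varepsilon}{\sqrt\eta}.$$
By Proposition 3.3,
$$G_r(s,t_*)=-v_1<-v_0\le G_r(s,t_\pm(v_0)).$$
So the interval $J=\{t:G_r(s,t)<-v_0\}$ has length at most $C'\varepsilon/\sqrt\eta$.

Now consider the points $h(u_1(v_0),v_0)$ and $h^c$, where $G_r$ equals $-v_0$ and $-v_c$. Take their midpoint in each of the two coordinate systems of (6). Both midpoints lie in $\{s\}\times J$. They are at least $c\eta^2$ apart, because $\log(1+e^{h_1})$ is uniformly convex on bounded intervals. Hence $\eta^{5/2}\le C''\varepsilon$. ∎

Since $X(u_c,v)\ge e^{\mu(v)}$, with equality at $v_c$, we obtain the uniform bound
$$X(u_c,v_c)-X(u_c,v_c-\varepsilon)\le C\varepsilon^{2/5}.\tag{10}$$

**Proposition 4.3.** *The exponent $\beta$ equals $1/2$.*

*Proof.* By (10), $\beta\ge2/5$. Since $h_{1,v}(u_1)=-1/h_{2,u}(u_1)\to\infty$, we have $\beta<1$.

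On a small fixed complex disc around $u_c$, write $h_{i,u}=(u-u_i)\lambda_i$. The functions $\lambda_i$ are holomorphic and bounded away from zero. Both $\lambda_i$ and $u_i$ differ from their values at $v_c$ by $O(\varepsilon^\beta)$. Put
$$\varphi_i=h_{i,v}/\lambda_i=O(\varepsilon^{\beta-1}),\qquad\kappa_i=\lambda_{i,u}/\lambda_i,\qquad\Delta=u_2-u_1.$$
Equation (9) reads
$$(u-u_1)(\varphi_2-\varphi_1)=\frac1{\lambda_1\lambda_2}-\Delta\varphi_1.$$
Setting $u=u_1$ gives $\Delta\asymp\varepsilon^{1-\beta}$, because $\varphi_1(u_1)\asymp\varepsilon^{\beta-1}$. So the right side is bounded. By the maximum principle, $\varphi_2-\varphi_1$ is bounded.

Differentiating $h_{i,u}(u_i,v)=0$ gives $u_i'=-(\varphi_{i,u}+\varphi_i\kappa_i)(u_i)$. With Cauchy's estimates this yields
$$\Delta'=\varphi_1(u_1)\big(\kappa_1(u_1)-\kappa_2(u_2)\big)+O(1).$$
The bracket is $\kappa+O(\varepsilon^\beta)$ for a constant $\kappa$.

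If $\kappa=0$, integration gives $\Delta=O(\varepsilon^{2\beta}+\varepsilon)$. Then $1-\beta\ge2\beta$, which contradicts $\beta\ge2/5$. So $\kappa\ne0$ and $\Delta\asymp\varepsilon^\beta$. Hence $\beta=1-\beta$. ∎

## 5. The derivative of $F$

For a rational cut $\sigma$, let $\xi(\sigma)$ be the point with coordinates $(u_c,v_c)$. The next lemma extends this definition to all cuts.

**Lemma 5.1.** *For every cut $\sigma$ at $r\in I$, the series $X_\sigma$ converges on the line $\xi_1+r\xi_2=-F(r)$ and has a unique minimum point $\xi(\sigma)$ there. If rational cuts $\sigma_n$ tend to $\sigma$, then $X_{\sigma_n}(\xi(\sigma_n))\to X_\sigma(\xi(\sigma))$.*

*Proof.* The points $\xi(\sigma_n)$ are bounded, and any limit point $\xi$ lies on the line. By (10) with $\varepsilon=1/L$, the terms of $X_{\sigma_n}(\xi(\sigma_n))$ with $m_1\ge L$ have sum $O(L^{-2/5})$, uniformly in $n$. The remaining exponents lie in a fixed finite set, because weights are bounded.

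We may therefore pass to the limit, both in the value of $X_{\sigma_n}$ and in the equation $\partial_uX_{\sigma_n}=0$. Since weights are bounded, $X_\sigma$ converges on the whole line. It is strictly convex there, and $\xi$ is a critical point. So $\xi$ is the unique minimum point. ∎

**Lemma 5.2.** *Let $r\in I$ be rational, $\sigma=r^\pm$ and $h\in\mathbb R^2$. Let $-\xi$ be the one-sided gradient of $G(\cdot,h)$ at $(1,r)$, taken from the side of $\sigma$. Then $X_\sigma(\xi)\le e^{h_1}$.*

*Proof.* Let $W$ be a finite partial sum of $X_\sigma$. Then $W\preceq X_{\sigma'}$ for all cuts $\sigma'$ near $\sigma$. Let $D$ be integral, with slope near $r$ and strictly on the side of $\sigma$. For $m\in\mathbb N^2$, (F2) and (F3) give
$$e^{nh_1}\,\vartheta_{-D-m}(e^h)\ge[\mathbf x^m]W^n\cdot\vartheta_{-D}(e^h).$$
Multiply $n,D,m$ by $j$, use $[\mathbf x^{jm}]W^{jn}\ge([\mathbf x^m]W^n)^j$, and let $j\to\infty$. This gives
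$$\log[\mathbf x^m]W^n\le nh_1+G(D+m,h)-G(D,h).$$
Let $D\to\infty$ along its ray, and then let its slope tend to $r$. The difference on the right tends to $-m\cdot\xi$. So each of the $O(n^2)$ terms of $W^n(\xi)$ is at most $e^{nh_1}$. Letting $n\to\infty$ gives $W(\xi)\le e^{h_1}$. ∎

*Proof of Theorem C.* Fix a cut $\sigma$ at $r$. Take rationals $r_n<r_n'$ with $r_n^+\to\sigma$ and $(r_n')^-\to\sigma$. Let $h^n$ be the point $h^c$ belonging to $r_n'$. Let $-\xi^n$ be the gradient of $G(\cdot,h^n)$ at $r_n^+$. By convexity,
$$F(r_n')=G_{r_n'}(h^n)\ge G_{r_n}(h^n)-\xi_2^n(r_n'-r_n)\ge F(r_n)-\xi_2^n(r_n'-r_n).$$

The uniform Lipschitz bound on $G$ shows that $\xi^n$ is bounded and that $\xi^n_1+r_n\xi^n_2\to-F(r)$. By Lemmas 5.2 and 5.1,
$$X_{r_n^+}(\xi^n)\le e^{h_1^n}\to X_\sigma(\xi(\sigma)).$$
By Fatou's lemma, every limit point of $\xi^n$ minimizes $X_\sigma$ on the line. So $\xi^n\to\xi(\sigma)$.

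Exchanging the roles of $r_n^+$ and $(r_n')^-$ gives the opposite bound on the difference quotient. Therefore
$$\frac{F(r_n')-F(r_n)}{r_n'-r_n}\to-\xi_2(\sigma).$$
Since $F$ is continuous, $F'(r)=-\xi_2(r)$ for irrational $r$, and $F'(r\pm)=-\xi_2(r^\pm)$ for rational $r$. By (8), the jump is $a\log f(\rho)$. Section 6 shows that $\rho=\rho_d$ and $f\neq1$, so the jump is positive. ∎

In particular, for $D=kd+D_0$ and $k\to\infty$,
$$H(D)=-D\cdot\xi(\sigma)+o(1),\tag{11}$$
where $\sigma=r^+$ if $\nu(D_0)\le0$ and $\sigma=r^-$ if $\nu(D_0)\ge0$.

## 6. Proof of Theorem B

Choose $d'\in\mathbb Z^2$ with $d'\wedge d=1$, and use the coordinates $z=\mathbf x^d$ and $w=\mathbf x^{d'}$. The $w$-degree of $\mathbf x^m$ is $\tau(m)=a\nu(m)$. In this section, bracket subscripts refer to $\tau$, and a prime on a function denotes $w\partial_w$.

Superscripts $\pm$ refer to the cuts $r^\pm$, and the default cut is $r^+$. Thus $\xi(r^\pm)$ is the point $(\rho,w_c^\pm)$, and (8) says $X^-(z,w)=X^+(z,wf(z))$, and likewise for $Y$.

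### 6.1 Singular parts

Let $\zeta$ range over the finitely many points of $|z|=\rho$ at which some coefficient of $X$ or $Y$ is singular. By positivity and Proposition 4.3, the $z$-derivatives of these coefficients are $O((\rho-|z|)^{-1/2})$ near that circle. So
$$X(z,w)=X(\zeta,w)-\dot X_\zeta(w)\sqrt{1-z/\zeta}+\text{higher powers}.$$
We use the same notation for other functions, and write $c_\zeta$ for the corresponding coefficient of $\log f$.

The most singular term of (9) gives $X'\dot Y_\zeta=Y'\dot X_\zeta$ at $z=\zeta$. So for each of the two cuts there is a rational function $g_\zeta^\pm(w)$ with
$$\dot X_\zeta=g_\zeta X',\qquad\dot Y_\zeta=g_\zeta Y'.\tag{12}$$

The top term of $X^+$ is the monomial $x$, and the bottom term of $Y^-$ is the monomial $y$. Together with (8), this gives
$$g_\zeta^+(\infty)=0,\qquad g_\zeta^-(0)=0,\qquad g_\zeta^-(w)=g_\zeta^+(wf(\zeta))+c_\zeta.\tag{13}$$
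Expand $g_\zeta^+=\sum_{n\ge1}g^+_{\zeta,n}w^{-n}$ at $\infty$, and $g_\zeta^-=-\sum_{n\ge1}g^-_{\zeta,n}w^n$ at $0$.

**Lemma 6.1.** *For each $n\ge1$,*
$$N_{kd\mp nd'}=\frac{k^{-5/2}}{2\sqrt\pi}\Big(\sum_\zeta g^\pm_{\zeta,n}\zeta^{-k}+o(\rho^{-k})\Big).$$
*Every pole $w_*$ of $g_\zeta^+$ satisfies*
$$|w_*|\le w_c^+,\qquad|w_*/f(\zeta)|\ge w_c^-.\tag{14}$$

*Proof.* By symmetry it suffices to treat the upper sign. We use induction on $n$. Let $E=kd-nd'+(1,0)$. Expand $X=A(x)$ using
$$\theta_p^{-1}\mathbf x^m=\mathbf x^m\exp\Big(\sum_{D\in\mathbb Z_{>0}p}(m\wedge D)N_D\mathbf x^D\Big).$$
Then $[\mathbf x^E]X$ is a sum over sequences $D^1,\dots,D^s$ with $\tau(D^i)<0$, nonincreasing slopes, and sum $kd-nd'$. Such a sequence contributes
$$\prod_i(m^{i-1}\wedge D^i)N_{D^i},\qquad m^i=(1,0)+D^1+\dots+D^i,$$
divided by the factorials of the lengths of the runs of equal slope.

We have $s\le n$. In the $\ell^1$ norm, $|\tau(D)|/|D|$ increases with the slope, so $|D^i|\le n|D^j|$ for $i<j$. Hence $m^{i-1}\wedge D^i=O(|D^i|)$ and $|D^s|\ge ck$.

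By induction, a sequence with $s\ge2$ contributes $O(\rho^{-k}\prod_i|D^i|^{-3/2})$. So the sequences with $|m^{s-1}|>M$ contribute $O(M^{-1/2}k^{-3/2}\rho^{-k})$ in total. Group the others by $m=m^{s-1}$, and note that $m\wedge D^s=k\tau(m)+O_M(1)$. We obtain
$$[\mathbf x^E]X=(bk+O(1))N_{kd-nd'}+\sum_m k\tau(m)\,[\mathbf x^m]X\cdot N_{E-m}+\big(O(M^{-1/2})+o(1)\big)k^{-3/2}\rho^{-k}.$$
The sum is over $|m|\le M$ with $\tau(E)<\tau(m)<b$.

Write $E=k_Ed+\tau(E)d'$. By singularity analysis [FS, Ch. VI–VII] and (12), the left side equals
$$\frac{k^{-3/2}}{2\sqrt\pi}\Big(\sum_\zeta\zeta^{-k_E}[w^{\tau(E)}]\big(g_\zeta^+X'(\zeta,w)\big)+o(\rho^{-k})\Big).$$
Let $k\to\infty$ and then $M\to\infty$. By induction, the terms containing $g^+_{\zeta,n'}$ with $n'<n$ match the sum over $m$. What remains is the asserted formula.

If $D=kd-nd'$ has divisibility $j$, then $j\mid n$, and (F1) gives $jN_D=\sum_{i\mid j}(-1)^{i-1}c_{D/i}/i$. By induction on $n$, $c_D=O(\rho^{-k})$. Hence $N_D\ge-O(\rho^{-k/2})$.

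Since $\rho<1$, it follows that $\sum_\zeta g^+_{\zeta,n}(\rho/\zeta)^k\ge-o(1)$. Multiplying by $(\zeta/\rho)^k$ and taking Cesàro means gives $|g^+_{\zeta,n}|\le g^+_{\rho,n}$ for every $\zeta$.

By (12), the only possible positive pole of $g_\rho^+$ is $w_c^+$. By Pringsheim's theorem its series converges for $|w|>w_c^+$, and hence so does the series of every $g_\zeta^+$. This is the first inequality in (14). The second follows by symmetry and (13). ∎

### 6.2 There is only one pole

Let $\Theta_j=\Psi_{r^+}\vartheta_{-jd}$.

**Lemma 6.2.** *Suppose that $|\zeta|=\rho$, that (14) holds, and that $(\zeta,w_*)\ne(\rho,w_c^+)$. Then $z^j\Theta_j(z,w)\to1$ as $j\to\infty$, for all $(z,w)$ near $(\zeta,w_*)$ with $|z|<\rho$.*

*Proof.* Put
$$W_K=X^{-K}\Theta_j=A(x^{-K}S\vartheta_{-jd}),\qquad R=[\Theta_j]_{\ge0}-z^{-j}.$$
An exponent with $\nu\ge0$ and positive second coordinate lies in $\mathbb N^2$. So by Lemmas 3.2(b) and 3.1(a), the series $R$ and $[W_K]_{\ge0}$ for $K\ge1$ are $\succeq0$ and have exponents in $\mathbb N^2$. By Proposition 3.3,
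$$R(\rho,w_c^+)\le2abj^2\rho^{-j}.$$
We claim that $|R(z,w)|\le C\,R(\rho,w_c^+)$ near $(\zeta,w_*)$, with $C$ and the neighbourhood independent of $j$.

A monomial $z^kw^t$ with exponent in $\mathbb N^2$ and $t\ge0$ has $k\ge-Ct$. So for any $\delta>0$, in a small enough neighbourhood and for $|z|\le\rho$,
$$|z^kw^t|\le\rho^k(e^\delta|w_*|)^t.\tag{15}$$
This proves the claim if $|w_*|<w_c^+$.

Now suppose $|w_*|=w_c^+$. By (5), $\log(U_0P)=[\log(1+X)]_{\ge0}$ and $\log Q=[\log(1+Y)]_{<0}$. Using (3) and $Y=y(U_0P)^{\ell_1}$, we find
$$[xy^{\lfloor r\rfloor+1}]\log Q=\ell_1\sum_{i\le r}(-1)^{\lfloor r\rfloor-i}\binom{\ell_2}i=\ell_1\binom{\ell_2-1}{\lfloor r\rfloor}\ne0.$$
So $X$ contains $x$, $xy$ and some $x^2y^i$. The triangle inequality for $|X(\zeta,w_*)|$ is therefore strict. Hence there is $\gamma>0$ such that $|X(z,w)|\le e^{-\gamma}X(\rho,w_c^+)$ nearby.

Let $L$ bound $|\tau|$ on the exponents of $X$. For $K\ge0$ put
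$$Z_K=[W_K]_{>(K+1)L}-X[W_{K+1}]_{>(K+2)L}=\big[X\,[W_{K+1}]_{\le(K+2)L}\big]_{>(K+1)L}.$$
Only terms of $W_{K+1}$ of positive degree enter the last expression. So $Z_K\succeq0$, its exponents lie in $\mathbb N^2$, and its degrees lie in $[0,(K+3)L]$.

The degrees of the $W_K$ are bounded above independently of $K$, so the sum $\sum_KX^KZ_K$ is finite and telescopes to $[R]_{>L}$. After adding $[R]_{\le L}$ to $Z_0$, we have
$$R=\sum_KX^KZ_K.$$
Applying (15) with $\delta=\gamma/L$ to each $Z_K$ proves the claim, with $C=e^{3\gamma}$.

By symmetry, the same bound holds for $[\Theta_j]_{<0}$. For this part we use the cut $r^-$, the coordinate $w/f(z)$, and the second inequality in (14). Thus $|\Theta_j-z^{-j}|\le C'j^2\rho^{-j}$, and the lemma follows. ∎

**Proposition 6.3.** *The only pole of any $g_\zeta^+$ is the pole $w_c^+$ of $g_\rho^+$.*

*Proof.* Suppose $(\zeta,w_*)$ is another pole. By (13), $w_*\ne0,\infty$. By Lemma 6.1, Lemma 6.2 applies. We will show that the curve at $z=\zeta$ is not immersed at $w_*$, while nearby curves are embedded there, and that this is impossible.

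Consider the cluster surface
$$\mathcal U=\{x_0x_2=1+x_1^{\ell_2},\ \ x_1x_3=1+x_2^{\ell_1}\}\subset\mathbb C^4.$$
At each point, one of $(x_1,x_2)$, $(x_1,x_3)$, $(x_0,x_2)$ is a local coordinate system, and in each of these $\Omega=d\log x_1\wedge d\log x_2$ is regular. The four $x_i$ generate the cluster algebra [BFZ], so theta functions are regular on $\mathcal U$.

Choose branches of the roots near $(\zeta,w_*)$, and put
$$\phi(z,w)=(\hat y^{-1/\ell_1}U,\ x^{1/\ell_2}Q,\ \hat y^{1/\ell_1}P,\ x^{-1/\ell_2}V).$$
By (5), $\phi$ takes values in $\mathcal U$. By (4) and (5), the coefficients in $w$ of $P,Q,U,V$ are polynomials in $z^{\pm1}$, $f^{-1}$ and the coefficients of $X$ and $Y$. So $\phi$ is holomorphic for $|z|<\rho$, and it has an expansion at $\zeta$ as in §6.1.

*Step 1: $\phi(\zeta,\cdot)$ is not immersive at $w_*$.* For generic $w$, each $x_i$ is locally a holomorphic function of $(X,Y)$. So (12) gives $\dot x_i=g_\zeta^+x_i'$. The left side is holomorphic at $w_*$, so every $x_i'$ vanishes there.

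*Step 2: for $0<|z|\le\rho$, the map $w\mapsto(X,Y)$ is birational onto its image.* Since $f(z)\ne0$, the pole orders of $(X,Y)$ are exactly $(b,\ell_1b-a)$ at $\infty$ and $(\ell_2a-b,a)$ at $0$. There are no other poles. Write $\mathbb C(X,Y)=\mathbb C(\psi)$ by Lüroth's theorem.

If $\psi(0)=\psi(\infty)$, the two pairs of orders are proportional, which is false for $d\in\mathcal C$. Otherwise $\psi$ is totally ramified at $0$ and $\infty$. Its degree then divides both $a$ and $b$, so it is 1.

*Step 3: for $z$ near $\zeta$ with $|z|<\rho$, $\phi(z,\cdot)$ is an injective immersion on a fixed disc around $w_*$.* By (9), $\phi^*\Omega$ is a nonzero constant times $d\log w\wedge d\log z$. So $\phi$ is a local biholomorphism.

If $\phi(z_1,w_1)=\phi(z_2,w_2)$, then every $\Theta_j$ takes the same value at the two points. Lemma 6.2 gives $(z_1/z_2)^j\to1$, so $z_1=z_2$.

The local biholomorphism $\phi^{-1}\circ\phi$ between the two points therefore preserves $z$, as well as $d\log w\wedge d\log z$. So it has the form $w\mapsto\lambda(z)w$. Step 2 forces $\lambda=1$, and hence $w_1=w_2$.

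*Step 4.* In local coordinates on $\mathcal U$, consider the holomorphic map
$$(w_1,w_2)\mapsto\frac{\phi(z,w_1)-\phi(z,w_2)}{w_1-w_2}\in\mathbb C^2.$$
For $z=\zeta$ it vanishes at $(w_*,w_*)$ by Step 1, and this zero is isolated by Step 2. An isolated zero of a holomorphic map $\mathbb C^2\to\mathbb C^2$ persists under small uniform perturbations. This contradicts Step 3. ∎

### 6.3 Conclusion

By Proposition 6.3 and (13), $g_\zeta^\pm=0$ and $c_\zeta=0$ for $\zeta\ne\rho$.

At $\zeta=\rho$ we have $\dot X_\rho(w_c^+)>0$. The function $X'$ has a simple zero at $w_c^+$, with positive derivative. So (12) and (13) give
$$g_\rho^+=\frac{c\,w_c^+}{w-w_c^+},\qquad g_\rho^-=\frac{c\,w}{w-w_c^-},\qquad c=c_\rho>0.$$
In particular $f$ is singular at $\rho$. Hence $f\ne1$, and $\rho_d=\rho$ is algebraic. By Proposition 4.1, $\rho_d=e^{-H(d)}<1$ and $1<f(\rho_d)<\infty$.

Apply Lemma 6.1 for $n\ge1$, and singularity analysis of $\log f$ for $n=0$. For $D=kd\mp nd'$ this gives
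$$N_D\sim\frac c{2\sqrt\pi}\,k^{-5/2}\rho^{-k}(w_c^\pm)^{\pm n}=\frac c{2\sqrt\pi}\,k^{-5/2}e^{-D\cdot\xi(r^\pm)}.$$
Every sequence $kd+D_0$ has this form after a shift of $k$. Together with (11), this proves Theorem B with $C_d=c/(2\sqrt\pi)$. ∎

## References

- [BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III*, Duke Math. J. 126 (2005).
- [BLM] A. Burcroff, K. Lee, L. Mou, *Scattering diagrams, tight gradings, and generalized positivity*, arXiv:2409.15235.
- [C+] M. W. Cheung, M. Gross, G. Muller, G. Musiker, D. Rupel, S. Stella, H. Williams, *The greedy basis equals the theta basis*, arXiv:1508.01404.
- [CS] C. Córdova, S.-H. Shao, *Asymptotics of ground state degeneracies in quiver quantum mechanics*, arXiv:1503.03178.
- [FS] P. Flajolet, R. Sedgewick, *Analytic Combinatorics*, Cambridge, 2009.
- [GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).
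- [GMN] D. Gaiotto, G. Moore, A. Neitzke, *Four-dimensional wall-crossing via three-dimensional field theory*, Comm. Math. Phys. 299 (2010).
- [GP] M. Gross, R. Pandharipande, *Quivers, curves, and the tropical vertex*, Port. Math. 67 (2010).
- [GPS] M. Gross, R. Pandharipande, B. Siebert, *The tropical vertex*, Duke Math. J. 153 (2010).
- [KS] M. Kontsevich, Y. Soibelman, *Analyticity and resurgence in wall-crossing formulas*, arXiv:2005.10651.
- [LLZ] K. Lee, L. Li, A. Zelevinsky, *Greedy elements in rank 2 cluster algebras*, Selecta Math. 20 (2014).
- [Ma] T. Mainiero, *Algebraicity and asymptotics*, arXiv:1606.02693.
- [Ok] S. Okada, *On Douglas' conjecture for $m$-Kronecker quivers*, arXiv:2611.04862.
- [R1] M. Reineke, *Poisson automorphisms and quiver moduli*, arXiv:0804.3214.
- [R2] M. Reineke, *Cohomology of quiver moduli, functional equations, and integrality of Donaldson–Thomas type invariants*, arXiv:0903.0261.
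- [RW] M. Reineke, T. Weist, *Refined GW/Kronecker correspondence*, arXiv:1103.5283.
- [We] T. Weist, *Localization in quiver moduli spaces*, arXiv:0903.5442.
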